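# Excluding a biclique and a wall as induced minors: treewidth $2^{\Theta(\sqrt{\log n})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $n$-vertex graph with no $K_{t,t}$ and no $t\times t$ wall as an induced minor has tree-independence number $2^{O_t(\sqrt{\log n})}$. If its clique number is bounded, the same bound holds for its treewidth. We also construct graphs of arbitrarily large girth that exclude both induced minors, with $t=500$, and have treewidth $\Omega(2^{\sqrt{2\log n}})$. Thus the upper bound is optimal up to the constant in the exponent, and the conjectured polylogarithmic bounds are false.

## 1. Introduction

Graphs are finite and simple, and $\log$ has base 2. An *induced minor* is obtained by deleting vertices and contracting edges. Let $\mathcal C_t$ be the class of graphs that have neither $K_{t,t}$ nor the wall $W_{t\times t}$ as an induced minor. Let $\mathcal C_t^*$ consist of its members with no clique of size $t$.

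We write $\omega$, $\alpha$ and $\operatorname{tw}$ for clique number, independence number and treewidth. The *tree-independence number* $\operatorname{tw}_\alpha(G)$ is the least $a$ such that $G$ has a tree decomposition whose bags all have independence number at most $a$.

**Previous results.** Chudnovsky, Codsi, Fischer and Lokshtanov [3] proved that $n$-vertex graphs in $\mathcal C_t^*$ have treewidth at most $2^{c\log^{1-\epsilon}n}$. Here $c$ and $\epsilon$ depend on $t$, and their $\epsilon$ tends to $0$ as $t$ grows. Chudnovsky, Codsi, E S and Lokshtanov [2] then proved a bound of the same form for $\operatorname{tw}_\alpha$ on all of $\mathcal C_t$. To our knowledge these are the best previous upper bounds.

The lower bound recorded in [2] is $\Omega(\log n)$, given by layered wheels [6, 12]. Polylogarithmic upper bounds were conjectured, both for treewidth on $\mathcal C_t^*$ (see [3, Conjecture 1.1]) and for $\operatorname{tw}_\alpha$ on $\mathcal C_t$ (see [2, 4]).

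**New results.** We show that $\epsilon=1/2$ works for every $t$, and that no larger value works once $t\ge500$.

**Theorem 1.** *For every $t$ there is $c$ such that every $G\in\mathcal C_t$ with $n\ge2$ vertices satisfies*
$$\operatorname{tw}_\alpha(G)\le 2^{c\sqrt{\log n}}\qquad\text{and}\qquad \operatorname{tw}(G)\le \omega(G)^c\,2^{c\sqrt{\log n}}.$$

**Theorem 2.** *For all integers $g\ge14$ and $n\ge1$ there is an $n$-vertex graph $G$ of girth greater than $g$ that belongs to $\mathcal C_t^*$ for every $t\ge500$ and satisfies*
$$3\operatorname{tw}_\alpha(G)\ \ge\ \operatorname{tw}(G)+1\ \ge\ \frac{2^{\sqrt{2\log n}}}{14g}.$$

For each $t\ge500$, the maximum treewidth of an $n$-vertex graph in $\mathcal C_t^*$ is therefore $2^{\Theta(\sqrt{\log n})}$. So is the maximum tree-independence number in $\mathcal C_t$. In particular, both conjectures are false.

Theorem 1 follows from an induced version of Menger's theorem (Theorem 5.2), which by Lemma 7.1 is also optimal up to the constant in the exponent.

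**Method and credit.** Like the barrier argument of [3], our upper bound recurses into a small part of the graph that all paths must cross. The new point is that each step loses only a constant factor in the number of paths (Proposition 3.4 and Lemma 4.1).

Several auxiliary tools are known, and we include their short proofs.

- Lemmas 2.1 and 6.1 are versions of lemmas in [2].
- The contraction method of Lemmas 3.1 and 3.2 comes from [7, 9, 11].
- The sampling in Lemma 3.3 adapts the proof of the bipartite lemma of [3].
- Section 5 follows the container and linear programming method of [4], which builds on [10].

The lower bound, in Section 7, is independent of Sections 3–6.

## 2. Preliminaries

Two vertex sets *touch* if they intersect or an edge joins them. Otherwise they are *anticomplete*. An *anticomplete family* is a family of pairwise anticomplete nonempty connected sets.

An *$A$–$B$ path* is a path, possibly a single vertex, with first vertex in $A$ and last vertex in $B$. An *$A$–$B$ separator* is a vertex set meeting every such path. It may intersect $A\cup B$.

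An *$r$-mesh* is a pair $(\mathcal A,\mathcal B)$ of anticomplete families, each of size $r$, such that every member of $\mathcal A$ touches every member of $\mathcal B$. These are the "squiggly" bicliques of [2].

A mesh in an induced minor lifts to a mesh in the original graph. So a graph with no $r$-mesh has no $K_{r,r}$ induced minor. Every second row and every second column of a wall form a mesh. Consequently,

$$\text{a graph with no $233$-mesh belongs to $\mathcal C_t$ for every $t\ge500$.}\tag{1}$$

We use the theorems of Menger, Ramsey and Kővári–Sós–Turán, linear programming duality, and Mader's theorem that graphs excluding a fixed minor have bounded average degree. We need two further results.

An *$(s,s)$-constellation* is a graph consisting of an independent set of $s$ vertices and, disjoint from it, $s$ pairwise anticomplete induced paths, such that each of the $s$ vertices has a neighbour in each path. For example, $K_{s,s}$ is one.

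**Theorem A** (Chudnovsky, Hajebi and Spirkl [5]). *For every $s$ there is $r$ such that every graph with a $K_{r,r}$ induced minor has an induced subgraph that is a subdivision of $W_{s\times s}$, the line graph of such a subdivision, or an $(s,s)$-constellation.*

**Theorem B** (Bourneuf, Bucić, Cook and Davies [1]; Girão and Hunter [8]). *For every graph $F$ there is a polynomial $p$ such that, for every $s$, every graph of average degree at least $p(s)$ has a $K_{s,s}$ subgraph or an induced subdivision of $F$.*

**Lemma 2.1.** *For every $t$ there is $r\ge 2$ such that no graph in $\mathcal C_t$ has an $r$-mesh.*

*Proof.* Take $s$ large in terms of $t$, and take $r$ from Theorem A. Suppose $G$ has an $r$-mesh. Form $G'$ by replacing each vertex with two adjacent twins. Placing $\mathcal A$ in the first copies and $\mathcal B$ in the second gives a $K_{r,r}$ induced minor of $G'$. Apply Theorem A, and project the resulting induced subgraph to $G$. Projection preserves connectedness, touching and anticompleteness.

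Subdivided walls and their line graphs have no adjacent twins, so they project isomorphically to induced subgraphs of $G$. For large $s$ they contain $W_{t\times t}$ as an induced minor.

In a constellation, a vertex of the independent set is not a twin of a vertex of a path, because it has a neighbour in another path. So a constellation projects to a model of a $K_{s,s}$ induced minor. In every case $G\notin\mathcal C_t$. ∎

In the rest of this section and in Sections 3–6, fix $r\ge2$.

**Lemma 2.2.** *There is a positive integer $\gamma=\gamma(r)$ such that, for every integer $w\ge2$, every graph with clique number at most $w$ and no $K_{r,r}$ induced minor is $w^\gamma$-degenerate.*

*Proof.* Put $s=\binom{w+r-1}{r-1}$. By Ramsey's theorem, a $K_{s,s}$ subgraph would yield an induced $K_{r,r}$. Apply Theorem B, with $F=K_{r,r}$, to every induced subgraph. ∎

## 3. Finding anticomplete paths

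**Lemma 3.1.** *Let $V(G)$ be partitioned into connected parts. Suppose there are $s$ $A$–$B$ paths such that each part meets at most $\lambda$ of them. Then there are at least $s/\lambda$ $A$–$B$ paths such that no part meets two of them, and each nonempty intersection of a path with a part is a shortest path in that part between its ends.*

*Proof.* Contract the parts. A set of parts that separates those meeting $A$ from those meeting $B$ must meet all $s$ paths, so it has size at least $s/\lambda$. Apply Menger's theorem in the contracted graph, and lift the resulting paths using shortest paths inside the parts. ∎

**Lemma 3.2** ([7, 9]). *Put $\kappa=3\cdot9^{65}$. A graph of maximum degree at most $8$ with $\kappa k$ disjoint $A$–$B$ paths has $k$ pairwise anticomplete $A$–$B$ paths.*

*Proof.* Colour the vertices with 65 colours so that vertices of the same colour have disjoint closed neighbourhoods. For each colour in turn, apply Lemma 3.1 to the current graph. The parts are the closed neighbourhoods of its vertices of that colour, and the remaining singletons. Then keep only the subgraph induced by the new paths.

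Each step divides the number of paths by at most 9. It leaves at most three vertices in each part, so the surviving vertices of that colour have degree at most 2. We end with at least $3k$ disjoint paths in an induced subgraph of maximum degree at most 2. Each path touches at most two others, so $k$ of them are pairwise anticomplete. ∎

**Lemma 3.3.** *There is $\mu=\mu(r)$ with the following property. Let $F$ be $d$-degenerate with no $K_{r,r}$ induced minor, let $Z\subseteq V(F)$, and let $\Delta\ge2d\ge2$. Call a vertex outside $Z$* heavy *if it has more than $\Delta$ neighbours in $Z$, and* light *otherwise. Then:*

1. *at most $2d|Z|/\Delta$ vertices are heavy;*
2. *at most $\mu d\Delta|Z|$ pairs of vertices of $Z$ are adjacent or have a common light neighbour.*

*Proof.* If $U$ is the set of heavy vertices, then $\Delta|U|\le d(|U|+|Z|)$. This gives the first claim.

Orient $F$ with all outdegrees at most $d$. Partition the light vertices into $d+1$ independent sets, and fix one of them, $I$. Let $e$ be the number of nonadjacent pairs in $Z$ with a common neighbour in $I$.

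Select each vertex of $Z$ independently with probability $p=1/(4\Delta)$. The set $Z^*$ of selected vertices with no selected outneighbour is independent. Define a graph $\Gamma$ on $Z^*$ by joining $z$ and $z'$ when some $v\in I$ has $N(v)\cap Z^*=\{z,z'\}$.

The 1-subdivision of $\Gamma$ is an induced subgraph of $F$, so every minor of $\Gamma$ is an induced minor of $F$. By Mader's theorem, $|E(\Gamma)|\le\mu_0|Z^*|$ for some $\mu_0=\mu_0(r)$.

Consider one of the $e$ pairs, say $z,z'$, with common neighbour $v\in I$. It is an edge of $\Gamma$ if $z,z'$ are selected, but none of their outneighbours and no other neighbour of $v$ is selected. This forbids at most $2d+\Delta\le2\Delta$ vertices of $Z$, so it has probability at least $p^2/2$. Taking expectations gives $ep^2/2\le\mu_0p|Z|$, that is, $e\le8\mu_0\Delta|Z|$.

Now sum over the $d+1$ choices of $I$, and add the at most $d|Z|$ adjacent pairs. ∎

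The next proposition is the main step. It is essential that $\delta$ does not depend on $x$ or on the size of the graph.

**Proposition 3.4.** *Let $k\ge1$ and $\delta=1/(2(r+2)\kappa k)$. The following holds for every integer $x$ that is sufficiently large in terms of $r$ and $k$.*

*Let $G$ have no $K_{r,r}$ induced minor, and suppose $(\omega(G)+1)^\gamma\le x$. Let $\mathcal P$ be a family of $H\ge x^{11r}$ disjoint induced $A$–$B$ paths covering $V(G)$. Suppose a set $Z\supseteq A\cup B$ satisfies:*

- *(i) each path of $\mathcal P$ has at most $x$ vertices in $Z$;*
- *(ii) each component of $G-Z$ meets at most $\delta H$ paths of $\mathcal P$;*
- *(iii) for each $P\in\mathcal P$, each component of $G-Z$ has at most two neighbours in $Z\cap P$, and if it has two, they are consecutive among the vertices of $Z$ on $P$.*

*Then $G$ has $k$ pairwise anticomplete $A$–$B$ paths.*

*Proof.* We sample a few paths and then reroute twice to reach maximum degree at most 8. Implicit constants depend only on $r$ and $k$. Put $\Delta=H/x^7$. Then $\Delta\ge2x$ and $|Z|\le xH$.

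*Exceptional vertices and pairs.* By Lemma 2.2, $G$ is $x$-degenerate. Apply Lemma 3.3 to $(G,Z)$, and let $U$ be the set of heavy vertices. Then $|U|\le2x^9$.

Call the components of $G-Z-U$ *blobs*. Let $F$ be obtained from $G-U$ by contracting every blob. The blobs form an independent set in $F$, so $\omega(F)\le\omega(G)+1$. Hence $F$ is also $x$-degenerate. Applying Lemma 3.3 to $(F,Z)$ classifies the blobs as heavy or light, and at most $2x^9$ are heavy.

The common neighbourhood of any $r$ blobs has no independent set of size $r$, so it has fewer than $r(x+1)$ vertices. Let $U'$ be the set of vertices of $Z$ with neighbours in at least $r$ heavy blobs. It follows that $|U'|=O(x^{9r+1})$.

Call a pair of vertices of $Z$ *linked* if it is counted in Lemma 3.3(2) for $G$ or for $F$. There are at most $2\mu x\Delta|Z|=O(H^2/x^5)$ linked pairs.

*Sampling.* Choose $s=x^2$ members of $\mathcal P$ independently and uniformly at random. We claim that each of the following fails with probability $O(1/x)$.

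- (S1) The sampled paths are distinct and avoid $U\cup U'$.
- (S2) No linked pair has its vertices on two different sampled paths.
- (S3) Each component of $G-Z$ meets at most $2\delta s$ sampled paths.

For (S1), the failure probability is at most $(s^2+s|U\cup U'|)/H=O(x^{9r+3}/H)$, and $11r\ge9r+4$. For (S2), it is $O(s^2/x^5)$.

For (S3), let $p_D\le\delta$ be the fraction of $\mathcal P$ meeting the component $D$. By (i), and since the ends of each path lie in $Z$, we have $\sum_Dp_D\le x$. Chebyshev's inequality bounds the failure probability by
$$\sum_D\frac{sp_D}{(\delta s)^2}\le\frac1{\delta^2x}.$$

Fix a sample satisfying (S1)–(S3). Let $Z'$ be the set of vertices of $Z$ on sampled paths. Call two vertices of $Z'$ *consecutive* if they are consecutive among the vertices of $Z$ on one sampled path.

Let $G_1$ be the subgraph induced by $Z'$ and all the blobs. It contains the sampled paths. Since these paths are induced, (S1), (S2) and (iii) give two properties of $G_1$.

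- (a) Each $z\in Z'$ has neighbours in at most $r-1$ heavy blobs. Its neighbours in $Z'$ are consecutive with it.
- (b) Each light blob, and each single vertex of $G_1-Z'$, has at most two neighbours in $Z'$. If it has two, they are consecutive.

*First rerouting.* Apply Lemma 3.1 to $G_1$ and the sampled paths. The parts are the blobs and the singletons of $Z'$, and $\lambda=2\delta s\ge1$. We obtain a family $\mathcal Q$ of at least $1/(2\delta)=(r+2)\kappa k$ disjoint $A$–$B$ paths. Let $G_2$ be the subgraph induced by their union.

Each blob meets $G_2$ in an induced path or not at all, and distinct blobs are anticomplete. By (b), every vertex of $G_2-Z'$ therefore has degree at most 4 in $G_2$.

Suppose $Q\in\mathcal Q$ meets a light blob. Since the ends of $Q$ lie in $Z'$, it enters and leaves the blob through distinct vertices of $Z'$. By (b), $Q$ contains all neighbours of that blob in $Z'$.

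Together with (a), this shows that for $z\in Z'\cap V(G_2)$, the set $N_{G_2}[z]$ meets at most $r+2$ members of $\mathcal Q$. These are the path containing $z$, at most two paths containing neighbours of $z$ in $Z'$, and at most $r-1$ paths meeting adjacent heavy blobs.

*Second rerouting.* Assign each vertex of $G_2-Z'$ that has a neighbour in $Z'\cap V(G_2)$ to one such neighbour. Let $S_z$ consist of $z$ and the vertices assigned to it. Apply Lemma 3.1 to $G_2$ and $\mathcal Q$. The parts are the sets $S_z$ and the remaining singletons, and $\lambda=r+2$.

We obtain at least $\kappa k$ disjoint $A$–$B$ paths. The subgraph $G_3$ induced by their union contains at most three vertices of each $S_z$.

Let $z\in Z'\cap V(G_3)$. By (a) and (b), every neighbour of $z$ in $G_3$ lies in $S_z$, or in $S_{z'}$ for one of the at most two vertices $z'$ consecutive with $z$. Hence $|N_{G_3}[z]|\le9$. So $G_3$ has maximum degree at most 8, and Lemma 3.2 completes the proof. ∎

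## 4. The recursion

Fix integers $k\ge r$ and $w\ge1$. An *obstruction of order $h$* is a graph $G$ with $h$ disjoint paths covering $V(G)$, each with a specified direction, such that:

- $G$ has no $r$-mesh and $\omega(G)\le w$;
- $G$ has no $k$ pairwise anticomplete $A$–$B$ paths, where $A$ and $B$ are the sets of first and last vertices of the $h$ paths.

Its *length* is the total number of edges of the paths, which equals $|V(G)|-h$. Let $\ell(h)$ be the minimum length of an obstruction of order $h$, or $\infty$ if there is none.

Take $\delta$ from Proposition 3.4, and put
$$M=\lceil2r/\delta\rceil,\qquad C=\Big\lceil\frac2\delta\binom Mr\Big\rceil .$$
These constants do not depend on $w$.

**Lemma 4.1.** *There is $x_0=x_0(r,k)\ge 2M$ such that, for all integers $x\ge\max\{x_0,(w+1)^\gamma\}$ and $h\ge x^{11r}$,*
$$\ell(h)\ge1\qquad\text{and}\qquad\ell(Ch)\ge\Big\lfloor\frac x{2M}\Big\rfloor\,\ell(h).$$

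*Proof.* In an obstruction of length 0, every vertex is an $A$–$B$ path. The graph is $x$-degenerate, so it has an independent set of size at least $h/(x+1)\ge k$. This is a contradiction, and hence $\ell(h)\ge1$.

Put $H=Ch$. We may assume $\ell(H)<\infty$. Take a minimum-length obstruction $G$ of order $H$, with path family $\mathcal P$. By minimality, no graph $G-v$ has $H$ disjoint $A$–$B$ paths. In particular, the paths of $\mathcal P$ are induced.

*Cuts.* Call an $A$–$B$ separator of size $H$ a *cut*. A cut contains exactly one vertex of each path of $\mathcal P$. By Menger's theorem applied to $G-v$, every vertex $v$ belongs to a cut.

Let $X$ contain exactly one vertex of each path. Write $L(X)$ and $R(X)$ for the sets of vertices strictly before and strictly after $X$ on their paths. Then $X$ is a cut if and only if no edge joins $L(X)$ to $R(X)$.

Order the cuts by comparing their positions on every path. The least cut is $A$ and the greatest is $B$. The pathwise minimum $X\wedge Y$ of two cuts is a cut, since
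$$L(X\wedge Y)=L(X)\cap L(Y),\qquad R(X\wedge Y)=R(X)\cup R(Y).$$
By symmetry, so is the pathwise maximum $X\vee Y$.

For cuts $X\preceq Y$, put $G(X,Y)=G[R(X)\cap L(Y)]$. If $v$ is a vertex of $G(X,Y)$ and $T$ is a cut containing $v$, then $(T\vee X)\wedge Y$ is a cut strictly between $X$ and $Y$. Thus $G(X,Y)$ is empty whenever $Y$ is an immediate successor of $X$.

*A long chain.* Call $(X,Y)$ *thin* if each component of $G(X,Y)$ meets at most $\delta H$ paths of $\mathcal P$. Set $Z_0=A$. While $Z_i\ne B$, let $Z_{i+1}\succeq Z_i$ be a maximal cut such that $(Z_i,Z_{i+1})$ is thin.

An immediate successor gives a thin pair, so $Z_{i+1}\succ Z_i$. The process therefore ends with $Z_m=B$ for some $m$. By maximality, no pair $(Z_i,Z_{i+2})$ is thin.

Let $Z=Z_0\cup\dots\cup Z_m$. Each component of $G-Z$ is a component of some $G(Z_i,Z_{i+1})$, and has all its neighbours in $Z_i\cup Z_{i+1}$. So conditions (ii) and (iii) of Proposition 3.4 hold. Its conclusion fails, so condition (i) must fail. Hence $m\ge x$.

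*Smaller obstructions.* Fix $j$ with $0\le j<\lfloor x/(2M)\rfloor$, and put $X=Z_{2Mj}$ and $Y=Z_{2M(j+1)}$. For $Mj\le a<M(j+1)$, choose a component $D_a$ of $G(Z_{2a},Z_{2a+2})$ that meets more than $\delta H$ paths. These $M$ components are pairwise anticomplete.

There are more than $\delta MH$ incidences between these components and the paths. Paths meeting fewer than $r$ of the components account for at most $rH\le\delta MH/2$ incidences. So at least $\delta H/2$ paths meet at least $r$ of the components. By the choice of $C$, there are $r$ of the components and $h$ of the paths such that each chosen path meets each chosen component.

Take the subpaths from $X$ to $Y$ of these $h$ paths. Let $G'$ be the subgraph induced by their union, and let $A'$ and $B'$ be their sets of first and last vertices.

Let $Q$ be any $A'$–$B'$ path in $G'$, and let $D_a$ be a chosen component. Since $X\preceq Z_{2a}\preceq Y$, the path $Q$ contains a vertex $z\in Z_{2a}$. This vertex lies on a chosen path $P$. As $P$ meets $D_a$, its segment strictly between $Z_{2a}$ and $Z_{2a+2}$ is nonempty and contained in $D_a$. So $z$ has a neighbour in $D_a$, and $Q$ touches $D_a$.

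Therefore $k\ge r$ pairwise anticomplete $A'$–$B'$ paths in $G'$ would give an $r$-mesh in $G$. It follows that $G'$, with its $h$ subpaths, is an obstruction of order $h$. The subpaths used for different values of $j$ are edge-disjoint. Summing their lengths proves the lemma. ∎

**Theorem 4.2.** *For all $r,k$ there is $c$ with the following property. Let $n\ge2$, let $G$ have at most $n$ vertices and no $r$-mesh, and let $A,B\subseteq V(G)$. Then $G$ has $k$ pairwise anticomplete $A$–$B$ paths, or an $A$–$B$ separator of size at most $(\omega(G)+1)^c\,2^{c\sqrt{\log n}}$.*

*Proof.* We may assume that $k\ge r$ and that $G$ is nonempty. Put $w=\omega(G)$ and
$$x=\max\Big\{x_0,\ (w+1)^\gamma,\ 2M\big\lceil2^{\sqrt{\log n}}\big\rceil\Big\},\qquad j=\big\lceil\sqrt{\log n}\big\rceil,\qquad h=C^jx^{11r}.$$
Applying Lemma 4.1 $j$ times gives $\ell(h)\ge2^{j\sqrt{\log n}}\ge n$.

Suppose $G$ has no $k$ pairwise anticomplete $A$–$B$ paths. Any $h$ disjoint $A$–$B$ paths would then induce an obstruction of length less than $n$, which is impossible. Menger's theorem gives a separator of size less than $h$, and $h$ satisfies the stated bound. ∎

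## 5. Removing the clique number

**Lemma 5.1.** *Let $n\ge2$, and let $G$ have at most $n$ vertices and no induced $K_{r,r}$. Put $L=\lceil2r\ln n\rceil+1$. There is a family $\mathcal F$ of at most $(n+1)^L$ vertex sets, each of independence number at most $rL$, such that every clique is contained in a member of $\mathcal F$.*

*Proof.* Put $\theta=1-1/(2r)$. We show by induction on $j$ that, if $|U|<\theta^{-j}$, then the cliques of $G[U]$ have such a family with $j$ in place of $L$. This suffices, since $\theta^{-L}>n$. For $j=0$, take $\{\emptyset\}$.

For $j\ge1$, let $T$ be the set of vertices of $U$ with more than $\theta|U|$ neighbours in $U$.

Suppose $T$ contains an independent set of size $r$. Its common neighbourhood $Q$ in $U$ satisfies $|Q|\ge|U|/2$ and $\alpha(Q)<r$. Apply induction to $U\setminus Q$, and add $Q$ to every set obtained.

Otherwise $\alpha(T)<r$. For each $v\in U\setminus T$, apply induction to $N(v)\cap U$, and add $v$ to every set obtained. Take all these sets, together with $T$. ∎

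**Theorem 5.2.** *For all $r,k$ there is $c$ with the following property. Let $n\ge2$, let $G$ have at most $n$ vertices and no $r$-mesh, and let $A,B\subseteq V(G)$. Then $G$ has $k$ pairwise anticomplete $A$–$B$ paths, or an $A$–$B$ separator $S$ with $\alpha(S)\le2^{c\sqrt{\log n}}$.*

*Proof.* Assume there is an $A$–$B$ path, but there are no $k$ pairwise anticomplete ones. Take $\mathcal F$ from Lemma 5.1 and put $a=rL$. Choose weights $y_F\ge0$, for $F\in\mathcal F$, that minimize $f=\sum_Fy_F$ subject to
$$\sum_{F:\,F\cap P\ne\emptyset}y_F\ge1\quad\text{for every induced $A$–$B$ path }P.$$

*Bounding $f$.* By duality, there is a probability distribution on induced $A$–$B$ paths under which each $F\in\mathcal F$ is met with probability at most $1/f$. Sample $\lfloor f\rfloor$ paths independently, and put $b=\lceil\log|\mathcal F|\rceil+2=O(\log^2n)$.

A given $F$ meets at least $b$ sampled paths with probability at most
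$$\binom{\lfloor f\rfloor}{b}f^{-b}\le\frac1{b!}<\frac1{|\mathcal F|}.$$
So there is a sample in which every clique meets fewer than $b$ paths, counted with multiplicity.

An induced path meets a clique in at most two vertices. Hence the subgraph induced by this sample has clique number at most $2b$. Each of its $A$–$B$ separators has size at least $\lfloor f\rfloor/b$. Theorem 4.2 now gives $f\le2^{O(\sqrt{\log n})}$.

*Rounding.* Put $y(v)=\sum_{F\ni v}y_F$. Give $v$ length $\lambda(v)=0$ if $y(v)<1/(2n)$. Otherwise let $\lambda(v)$ be the largest number $2^{-i}\le y(v)$ with $i$ a nonnegative integer. Every $A$–$B$ path has total $y$-weight at least 1, and therefore total length at least $1/4$.

Let $d(v)$ be the least total length of a path from $A$ to $v$, including both ends. We ignore vertices that cannot be reached from $A$. Choose $\rho$ uniformly from $(0,1/4]$ and put
$$S=\{v:\ d(v)-\lambda(v)<\rho\le d(v)\}.$$
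On any $A$–$B$ path, the first vertex with $d(v)\ge\rho$ lies in $S$. So $S$ is a separator. It contains no vertex of length zero.

Let $V_i$ be the set of vertices of length $2^{-i}$. Only $O(\log n)$ of these sets are nonempty. Each $F\cap V_i$ is dominated by at most $a$ of its own vertices, and the values of $d$ at adjacent vertices of $V_i$ differ by at most $2^{-i}$. Thus $S$ can meet $F\cap V_i$ only if $\rho$ lies in one of $a$ intervals of length $3\cdot2^{-i}$. This has probability at most $12a2^{-i}$.

For an independent set $I\subseteq S\cap V_i$,
$$2^{-i}|I|\le\sum_{v\in I}y(v)\le a\sum_{F:\,F\cap V_i\cap S\ne\emptyset}y_F.$$
It follows that $\mathbb E\,\alpha(S\cap V_i)\le12a^2f$. Summing over $i$, some choice of $\rho$ gives $\alpha(S)=O(f\log^3n)$, which is at most $2^{O(\sqrt{\log n})}$. ∎

## 6. Proof of Theorem 1

**Lemma 6.1.** *There are $p,q$, depending only on $r$, with the following property. If $G$ has no $r$-mesh and $X_1,\dots,X_p$ is an anticomplete family, then for some $i\ne j$ there are no $q$ pairwise anticomplete $N[X_i]$–$N[X_j]$ paths.*

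*Proof.* Let $p=9r^4$, and let $q$ be large. Suppose that for each unordered pair $ij$ there is a family $\mathcal Q_{ij}$ of $q$ such paths. Since there is no $r$-mesh, at most $r\binom pr$ members of $\mathcal Q_{ij}$ touch $r$ or more of the sets $X_l$. Discard these members.

For two different index pairs, the bipartite graph recording which of their paths touch contains no $K_{r,r}$. By Kővári–Sós–Turán, it has $o(q^2)$ edges. So for large $q$, choosing $P_{ij}\in\mathcal Q_{ij}$ independently and uniformly gives pairwise anticomplete paths with positive probability. Fix such paths.

At most $rp^2$ triples $\{i,j,l\}$ of distinct indices have $P_{ij}$ touching $X_l$. A random $2r$-subset of $\{1,\dots,p\}$ contains at most $rp^2(2r/p)^3<1$ of these triples in expectation. Choose a subset containing none, and split it into sets $I,J$ of size $r$. The sets
$$X_i\cup\bigcup_{j\in J}V(P_{ij})\quad(i\in I)\qquad\text{and}\qquad X_j\quad(j\in J)$$
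form an $r$-mesh, a contradiction. ∎

*Proof of Theorem 1.* Take $r$ from Lemma 2.1 and $p,q$ from Lemma 6.1. Let $\beta=2^{O(\sqrt{\log n})}$ be the bound of Theorem 5.2 for $k=q$.

Work in an arbitrary induced subgraph $G'$ of $G$. For $S\subseteq V(G')$, let $\operatorname{big}(S)$ be the vertex set of the component of $G'-S$ with more than $|V(G')|/2$ vertices, or $\emptyset$ if there is none. Enlarging $S$ can only shrink $\operatorname{big}(S)$. We claim that
$$\text{some $S$ satisfies }\operatorname{big}(S)=\emptyset\text{ and }\alpha(S)\le3p\beta.\tag{2}$$

Say that $S$ *cuts off* $X$ if $\operatorname{big}(S)\cap N[X]=\emptyset$. Call a connected set *large* if no $S$ with $\alpha(S)\le\beta$ cuts it off. Any $N[X]$–$N[Y]$ separator cuts off $X$ or $Y$. So by Lemma 6.1 and Theorem 5.2, there is no anticomplete family of $p$ large sets.

Let $T$ be the set of vertices $v$ such that $\{v\}$ is large. Then $\alpha(T)<p$. Choose a maximal anticomplete family $X_1,\dots,X_l$ of inclusion-minimal large sets disjoint from $T$. Then $l<p$.

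Each $X_i$ has at least two vertices, so it is the union of two smaller connected sets. Neither is large. Hence some $S_i$ with $\alpha(S_i)\le2\beta$ cuts off $X_i$. Put $S^*=T\cup S_1\cup\dots\cup S_l$.

If $\operatorname{big}(S^*)$ is empty, then (2) holds. Otherwise $\operatorname{big}(S^*)$ is disjoint from $T$ and anticomplete to every $X_i$. By maximality it contains no large set, so some $S'$ with $\alpha(S')\le\beta$ cuts it off. Then
$$\operatorname{big}(S^*\cup S')\subseteq\operatorname{big}(S^*)\cap\operatorname{big}(S')=\emptyset,$$
and $\alpha(S^*\cup S')\le p+2(p-1)\beta+\beta\le3p\beta$. This proves (2).

Now apply (2) to $G$. Recursively construct path decompositions of the components of $G-S$, concatenate them, and add $S$ to every bag. If $G-S$ is empty, use the single bag $S$. The recursion has depth at most $\log n+1$. Every bag therefore has independence number at most $3p\beta(\log n+1)=2^{O(\sqrt{\log n})}$.

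By Lemma 2.2, $G$ is $((\omega(G)+1)^\gamma+1)$-colourable. Multiplying by this number of colours bounds the bag sizes and gives the treewidth bound. ∎

## 7. The lower bound

### 7.1 Construction

Fix $g\ge14$. A *strip of height $h$* is a graph whose vertices are partitioned into $h$ numbered induced paths, called *rows*, each running from left to right. A *slice* is an edgeless strip with one vertex in each row.

The *concatenation* $S_1S_2\cdots$ of strips of equal height is their disjoint union, together with an edge from the right end of each row to the left end of the corresponding row in the next strip. A *crossing path* of a strip is a path in it from the left end of some row to the right end of some row.

We define strips $G_i$ of height $2^i$. Let $G_0$ be a single vertex. Given $G_i$, put $h=2^i$, and let $Q$ be the concatenation of $g$ copies of $G_i$. Form two strips
$$
\begin{aligned}
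\text{upper:}\qquad&Q\;U\;Q\;X'_1\;Q\;X'_2\;\cdots\;Q\;X'_h\;Q,\\
\text{lower:}\qquad&Q\;X_1\;Q\;X_2\;\cdots\;Q\;X_h\;Q\;U'\;Q.
\end{aligned}
$$
Each occurrence of $Q$ is a new copy, and all the other symbols denote slices of height $h$. Write $U=\{u_1,\dots,u_h\}$ and $U'=\{u'_1,\dots,u'_h\}$ in row order. For every $j$, join $u_j$ to all of $X_j$, and join $u'_j$ to all of $X'_j$. The resulting strip, with the upper rows numbered first, is $G_{i+1}$.

We call $u_j$ and $u'_j$ *hubs*, and $X_j$ and $X'_j$ their respective *gates*. The sets $U$ and $U'$ are *hub columns*. These columns and gates, and all their later copies, have *rank* $i$.

**Lemma 7.1.** *No $G_i$ has three pairwise anticomplete crossing paths.*

*Proof.* This is clear for $G_0$. Assume it for $G_i$, and suppose $G_{i+1}$ has three such paths.

If they all avoid $U$, none can start in the upper strip. So all three cross the first copy of $G_i$ in the lower strip, a contradiction. Similarly, if they all avoid $U'$, they cross the last copy of $G_i$ in the upper strip.

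So let $j$ be the largest index for which $u_j$ lies on one of the paths, and let $j'$ be the smallest index for which $u'_{j'}$ does. Let $L$ consist of the vertices to the left of $X_j$ in the lower strip and those to the left of $X'_{j'}$ in the upper strip.

Every edge from $L$ to a vertex outside $L\cup X_j\cup X'_{j'}$ is incident with some $u_a$ with $a>j$, or with some $u'_a$ with $a<j'$. The paths avoid these hubs. They start in $L$ and end outside it, so each meets $X_j\cup X'_{j'}$. Each path therefore touches, and hence equals, the path containing $u_j$ or the path containing $u'_{j'}$. This is impossible for three paths. ∎

### 7.2 Excluding meshes

Fix $G=G_k$. For $0\le i\le k$, divide its rows into consecutive groups of $2^i$. The strips induced by these groups are the *lanes of level $i$*.

By downward induction on $i$, each such lane is a concatenation of *cells of level $i$*, which are of three kinds:

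- *blocks*, the copies of $G_i$ used in the construction;
- *gate slices*, intersections of the lane with gates of rank at least $i$;
- *hub slices*, intersections of the lane with hub columns of rank at least $i$.

A slice inherits the rank of its gate or column. A *run* is a sequence of consecutive cells of a lane. The *distance* between two cells of a lane is the difference of their positions. The same induction gives the following facts.

- (L1) Between any two slices of a lane there are at least $g$ blocks.
- (L2) For $i\ge1$, a slice of level $i$ splits into two slices of level $i-1$. A block of level $i$ splits into two runs of more than $g$ cells of level $i-1$. Each of these runs contains exactly one hub slice, of rank $i-1$.
- (L3) Every edge leaving a lane joins a hub to its gate, and its end in the lane belongs to a slice.

A hub slice $J$ of rank $l$ consists of consecutive hubs of one column. Their gates are cells of a single lane of level $l$, which is disjoint from the lane of $J$. The *shadow* of $J$ is the run from the first of these gates to the last. Its only slices are the gates of the hubs in $J$.

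Let $C$ be a cell. By (L1), at most one slice of its lane is within distance 7 of $C$. For $0\le\rho\le6$, let $R_\rho(C)$ be the union of the following cells.

- The *main run* consists of the cells within distance $\rho$ of $C$ in its lane.
- If the main run contains a hub slice $J$, at distance $\sigma$ from $C$, there is also a *side run*. It consists of the cells within distance $\rho-\sigma$ of the shadow of $J$, in the lane of that shadow.

By (L1), the side run has no slices outside the shadow. Define the *depth* of a cell in these runs to be the least $\rho$ at which it is included. All slices in these runs have the same depth.

**Lemma 7.2.** *Let $C$ be a cell and $0\le\rho\le4$. At most eight members of an anticomplete family touch $R_\rho(C)$ without being contained in $R_{\rho+2}(C)$.*

*Proof.* Choose $\tau\in\{\rho+1,\rho+2\}$ that is not the depth of a slice. The cells of depth $\tau$ are blocks, which we call *guards*. There are at most four guards. The row ends of a guard that face $R_{\tau-1}(C)$ are its *inner ends*, and the opposite row ends are its *outer ends*.

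If the main run of $R_\tau(C)$ contains a gate slice, call the hub of that gate *exceptional*. In this case there is no side run, so there are at most two guards.

By (L3) and the definition of the shadow, every edge leaving $R_{\tau-1}(C)$ ends at the exceptional hub or at an inner end of a guard. Every edge leaving a guard either goes to $R_{\tau-1}(C)$ or starts at an outer end.

Consider a connected set that avoids the exceptional hub, touches $R_{\tau-1}(C)$, and is not contained in $R_\tau(C)$. By the preceding paragraph, it contains a crossing path of a guard. By Lemma 7.1, each guard is crossed by at most two members of the family. The required count is therefore at most $\max\{4\cdot2,\ 2\cdot2+1\}=8$. ∎

**Lemma 7.3.** *The graph $G_k$ has no $233$-mesh.*

*Proof.* Suppose $(\mathcal A,\mathcal B)$ is a 233-mesh. Call a cell *popular* if it meets at least nine members of $\mathcal A$ or at least nine members of $\mathcal B$. The whole graph is a popular cell.

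For a cell $C$ of level $i$, define
$$\phi(C)=\begin{cases}(l,i)&\text{if its lane has a hub slice of rank $l$ within distance 7 of $C$,}\\(i,-1)&\text{otherwise.}\end{cases}$$
The first coordinate is always at least $i$. Choose a popular cell $C$ with $\phi(C)$ lexicographically smallest. Cells of level 0 are single vertices, so the level $i$ of $C$ is positive.

*The mesh is concentrated near $C$.* By symmetry, assume that $C$ meets nine members of $\mathcal A$. We apply Lemma 7.2 three times. First, some member of $\mathcal A$ lies in $R_2(C)$. Every member of $\mathcal B$ touches it, so at least 225 members of $\mathcal B$ lie in $R_4(C)$. Every member of $\mathcal A$ touches these, so at least 225 members of $\mathcal A$ lie in $R_6(C)$. Thus $R_6(C)$ contains a 225-mesh $(\mathcal A',\mathcal B')$ with $\mathcal A'\subseteq\mathcal A$ and $\mathcal B'\subseteq\mathcal B$.

*There is another popular cell.* Partition $R_6(C)$ into *pieces*: the cells of level $i-1$ in its main run, and the cells of its side run. They lie in at most three disjoint lanes. Let $\Gamma$ be the graph on the pieces in which two pieces are adjacent if an edge of $G$ joins them.

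The main run has at most 13 cells, and the side run has no hub slice. By (L2), at most 26 pieces are hub slices. By (L3), deleting these from $\Gamma$ leaves a disjoint union of paths. Hence $\Gamma$ has a path decomposition with bags of size at most 28.

For $A\in\mathcal A'$ and $B\in\mathcal B'$, the set $A\cup B$ is connected. So the bags containing a piece that meets $A\cup B$ form an interval. Any two of these sets touch, so the intervals pairwise intersect and therefore have a common bag.

The union of the pieces in that bag meets every $A\cup B$. It thus meets all members of $\mathcal A'$ or all members of $\mathcal B'$. Since $225>8\cdot28$, some piece $C'$ is popular.

*The new cell has $\phi(C')<\phi(C)$.* Suppose first that $C'$ is in the side run, and let $l$ be its level. Then $\phi(C)=(l,i)$. The cell $C'$ is within distance 6 of the shadow. By (L1), every hub slice of its lane is at distance at least 15 from the shadow. Hence $\phi(C')=(l,-1)<\phi(C)$.

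Now suppose that $C'$ is in the main run, so it has level $i-1$. If the first coordinate of $\phi(C')$ is $i-1$, we are done. Otherwise $\phi(C')=(l,i-1)$ with $l\ge i$. The hub slice within distance 7 of $C'$ is then half of a hub slice $J$ of rank $l$ in the lane of $C$.

By (L1) and (L2), the cell of level $i$ containing $C'$ is $J$ or is next to $J$. So $J$ is within distance 7 of $C$, and $\phi(C)=(l,i)>\phi(C')$.

Both cases contradict the choice of $C$. ∎

### 7.3 Proof of Theorem 2

*Treewidth.* Any two rows of $G_{i+1}$ touch. If both are upper rows or both are lower rows, this follows by induction. Otherwise it holds because upper row $j$ contains $u_j$, which has a neighbour in every lower row. So $G_k$ has a $K_{2^k}$ minor, and $\operatorname{tw}(G_k)+1\ge2^k$.

*Girth and colouring.* The edges outside the rows form vertex-disjoint stars, each consisting of a hub and its gate. Every cycle therefore contains a row segment joining two vertices of these stars. By (L1) at level 0, this segment has more than $g$ edges. So the girth exceeds $g$.

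Vertices outside the stars have degree at most 2, so $G_k$ is 3-colourable. This gives $3\operatorname{tw}_\alpha(G_k)\ge\operatorname{tw}(G_k)+1$.

*Size.* Put $n_i=|V(G_i)|$. With $h=2^i\le n_i$, we have
$$n_{i+1}=2(h+2)g\,n_i+2h(h+1)\le7g\,2^i\,n_i.$$
Consequently,
$$\log n_k\le\binom k2+k\log(7g)\le\tfrac12\big(k+\log(7g)\big)^2.$$

Given $n$, choose $k$ with $n_k\le n<n_{k+1}$. Then $\sqrt{2\log n}\le k+1+\log(7g)$, that is,
$$2^k\ge\frac{2^{\sqrt{2\log n}}}{14g}.$$

Add $n-n_k$ isolated vertices to $G_k$. The union of a mesh is connected, so by Lemma 7.3 the resulting graph has no 233-mesh. It is also triangle-free. By (1), it belongs to $\mathcal C_t^*$ for every $t\ge500$. ∎

## References

1. R. Bourneuf, M. Bucić, L. Cook and J. Davies. On polynomial degree-boundedness. *Advances in Combinatorics*, 2024.
2. M. Chudnovsky, J. Codsi, A. E S and D. Lokshtanov. Tree independence IX. A trichotomy for excluded induced minors. arXiv:2607.12090. Also titled *Induced-minor-closed classes have linear, square-root, or sub-polynomial tree-independence*.
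3. M. Chudnovsky, J. Codsi, D. Fischer and D. Lokshtanov. Induced minors and subpolynomial treewidth. arXiv:2512.18835.
4. M. Chudnovsky, A. E S and D. Lokshtanov. (Treewidth, clique)-boundedness and poly-logarithmic tree-independence. arXiv:2510.15074.
5. M. Chudnovsky, S. Hajebi and S. Spirkl. Induced subgraphs and tree decompositions XVI. Complete bipartite induced minors. arXiv:2410.16495.
6. M. Chudnovsky, M. Hatzel, T. Korhonen, N. Trotignon and S. Wiederrecht. Unavoidable induced subgraphs in graphs with complete bipartite induced minors. *SIAM J. Discrete Math.*, 2025.
7. P. Gartland, T. Korhonen and D. Lokshtanov. On induced versions of Menger's theorem on sparse graphs. Preprint, 2023.
8. A. Girão and Z. Hunter. Induced subdivisions in $K_{s,s}$-free graphs with polynomial average degree. *Int. Math. Res. Not.*, 2025.
9. K. Hendrey, S. Norin, R. Steiner and J. Turcotte. On an induced version of Menger's theorem. *Electron. J. Combin.* 31, 2024.
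10. V. Korchemna, D. Lokshtanov, S. Saurabh, V. Surianarayanan and J. Xue. Efficient approximation of fractional hypertree width. *FOCS*, 2024.
11. T. Korhonen. Grid induced minor theorem for graphs of small degree. *J. Combin. Theory Ser. B* 160, 2023.
12. N. L. D. Sintiari and N. Trotignon. (Theta, triangle)-free and (even hole, $K_4$)-free graphs. Part 1: Layered wheels. *J. Graph Theory* 97, 2021.
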